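\documentclass{amsart}
\usepackage{amsmath, amssymb}

\theoremstyle{definition}
\newtheorem{dfs}{Definition}[section]
\newtheorem{remss}[dfs]{Remarks}
\theoremstyle{plain}
\newtheorem{lms}[dfs]{Lemma}
\newtheorem{thms}[dfs]{Theorem}
\newtheorem{props}[dfs]{Proposition}
\newtheorem{cors}[dfs]{Corollary}

\newcommand{\C}{\mathrm{C}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\ran}{\mathrm{ran}\,}
\newcommand{\rank}{\mathrm{rank}\,}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\bm}{\overline{\mu}}

\begin{document}

\title[Classification in positive mean dimension]{A classification theorem for crossed products \\ of positive mean dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify a family of simple crossed products which do not absorb the Jiang--Su algebra. They come from
minimal actions of arbitrary countably infinite amenable groups which fibre into cubes over a free Cantor system.
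The family contains Villadsen algebras of the first type over cubes, and the crossed products of subshifts of
Lindenstrauss--Weiss type. The mean dimension of the fibres is an affine function on the states of $\K_0$, and we
show that it can be read off from the comparison theory of the algebra. When this function is continuous, it forms
a complete invariant together with ordered $\K$-theory: every isomorphism of invariants lifts, even between actions
of different groups. Every continuous non-negative affine function occurs. Over a uniquely ergodic Cantor system,
the invariant reduces to $\K$-theory and the radius of comparison.
\end{abstract}

\maketitle

\section{Introduction}

Villadsen's algebras \cite{V} showed that a simple nuclear C$^*$-algebra can retain the topology of spaces of very
large dimension, and Toms used them to refute Elliott's conjecture in its original form \cite{To2}. Toms and Winter
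then located the line between good and bad behaviour within this class: $\mathcal{Z}$-stability, strict comparison,
finite decomposition rank and slow dimension growth all hold or fail together \cite{TW}. The regularity conjecture
which grew out of their paper is now a theorem (\cite{EHS}, \cite{OA1}), and the unital algebras on the regular side
of the line are classified, subject to the Universal Coefficient Theorem (UCT), by $\K$-theory and traces
(\cite{GLN}, \cite{EGLN}, \cite{TWW}, \cite{CETWW}, \cite{CGSTW}).

Minimal dynamical systems produce algebras on both sides. Giordano, Putnam and Skau showed that crossed products by
minimal homeomorphisms of the Cantor set are determined by their ordered $\K$-theory, and gave this a dynamical
meaning \cite{GPS}. By recent work of Glasner and Liu, every free minimal action of a countably infinite amenable
group on a finite-dimensional compact metrisable space has a classifiable crossed product \cite{GL}. In the other
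direction, Lindenstrauss and Weiss built minimal subshifts of positive mean dimension by freezing some of the
coordinates of a shift on a cube \cite{LW}, and Giol and Kerr found Villadsen's obstruction in crossed products of
this kind \cite{GK}. The size of the obstruction is measured by Toms's radius of comparison \cite{To1}. Its
relation to mean dimension was studied by Niu \cite{Niu} and by Hirshberg and Phillips \cite{HP}, and for minimal
homeomorphisms it is exactly half of the mean dimension \cite{OA2}.

These results tell irregular algebras apart. Much less is known about when two of them are isomorphic. The first
such theorem is due to Elliott, Li and Niu, who classified Villadsen algebras over a fixed, suitably contractible
seed space by $\K_0$ and the radius of comparison \cite{ELN}. Elliott and Niu extended it from algebras modelled on
UHF algebras to algebras modelled on AF algebras, where the radius becomes a function \cite{EN}. Both theorems concern
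explicit AH systems with diagonal connecting maps.

In this paper we prove an isomorphism theorem for crossed products of positive mean dimension, with no inductive
limit decomposition given in advance. We consider minimal systems $X$ lying over a free minimal Cantor system $Z$, in
which every coordinate is either frozen by $Z$ or free to range over an interval. The density of the free coordinates
is an affine function $h$ of the invariant measure on $Z$. We show that if $h$ is continuous, then
\[
(\K_0,\ \K_0^+,\ [1],\ \K_1,\ h)
\]
is a complete invariant of $\C(X)\rtimes G$. The group $G$ may be any countably infinite amenable group. The algebra
remembers nothing more about $G$, the location of the free coordinates or the values of the frozen ones.

A word on scope is needed. We do not classify all crossed products of positive mean dimension: both the shape of
the fibres and the continuity of $h$ are used in the proof. What the theorem shows is that classification extends,
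over every free minimal Cantor system, along a whole cone of irregular algebras whose vertex $h=0$ is the usual
classifiable crossed product.

The plan of the proof, which is to match nearly all of the free coordinates and absorb the others, is that of
\cite{ELN}. Two new difficulties arise. First, for a general group the unmatched coordinates need not fall into
finite clusters, so they cannot be treated one matrix block at a time. We deal with them by a uniqueness theorem for
homotopies supported on a set of small measure. Second, the isomorphism between the crossed products of the two Cantor
systems is only known abstractly, and need not respect orbits or diagonals. We carry coordinates across it by
partial isometries and undo the resulting twist inside Rokhlin towers.

Section 2 collects facts about Cantor systems. Section 3 defines our class and states the main theorem. Sections 4
and 5 prove the isomorphism theorem, and Section 6 shows that $h$ is an invariant. Section 7 determines the range of
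$h$ and gives examples.

\section{Preliminaries and notation}

\subsection{Castles and transports}
Throughout, $G$ is a countably infinite amenable group acting freely and minimally on a Cantor set $Z$, and $M(Z)$ is
the simplex of invariant probability measures. Write $[m]=\{1,\ldots,m\}$. For a finite set $\Sigma$ we let $G$ act
on the first coordinate of $Z\times\Sigma$, and keep the name $\mu$ for the product of $\mu\in M(Z)$ with counting
measure. For a Borel set $P\subseteq Z\times\Sigma$ put
\[
P_\sigma=\{z:(z,\sigma)\in P\},\qquad \bm(P)=\sup_{\mu\in M(Z)}\mu(P).
\]
We use the standard {\it averaging principle}: if a continuous real function $f$ on a compact $G$-space has strictly
positive integral for every invariant probability measure, then $\sum_{s\in S}f(s\xi)>0$ for all points $\xi$ and all
sufficiently left invariant finite sets $S\subseteq G$.

A {\it castle} is a finite family $(V_j,S_j)$ of non-empty clopen sets $V_j\subseteq Z$ and finite {\it shapes}
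$S_j\subseteq G$ such that the {\it levels} $sV_j$, $s\in S_j$, partition $Z$. The action on $Z$ is almost finite
\cite{GL}, so there are castles whose shapes are as left invariant, and hence as large, as we please
\cite[Theorem 10.2]{Ke}. By subdividing the $V_j$ we can make the levels refine any given clopen partition.

A {\it transport} is an injective map $\theta$ from a clopen subset of $Z\times\Sigma$ to $Z\times\Sigma'$ whose domain
is a finite disjoint union of clopen {\it pieces} $P\times\{\sigma\}$, on each of which
$\theta(z,\sigma)=(gz,\sigma')$ for fixed $g\in G$ and $\sigma'\in\Sigma'$. Transports preserve every $\mu\in M(Z)$,
and the inverse of a transport is a transport.

\begin{lms}\label{match}
\begin{enumerate}
\item[(i)] Let $P\subseteq Z\times\Sigma$ and $Q\subseteq Z\times\Sigma'$ be clopen, let $\eta\ge0$, and suppose that
$\mu(P)<\mu(Q)+\eta$ for all $\mu\in M(Z)$. Then there is a transport from some $P^\circ\subseteq P$ into $Q$ with
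$\bm(P\setminus P^\circ)\le\eta$. If $\eta=0$, then $P^\circ=P$.
\item[(ii)] If $g$ is a continuous affine function on $M(Z)$ with $0<g<N$, then $g$ is a uniform limit of functions
$\mu\mapsto\mu(P)$ with $P\subseteq Z\times[N]$ clopen.
\end{enumerate}
\end{lms}

\begin{proof}
(i) Take a castle whose levels refine the sets $P_\sigma$ and $Q_{\sigma'}$. If its shapes are sufficiently
invariant, then for each $j$ the number of sets $sV_j\times\{\sigma\}$ in $P$ is less than the number in $Q$ plus
$\eta|S_j|$. Match as many of them as possible. What remains has measure at most $\eta\sum_j|S_j|\mu(V_j)=\eta$.

(ii) We may assume that $g(\mu)=\int f\,d\mu$ with $f$ locally constant. Take a castle with $f$ constant on levels
and $0<\sum_{s\in S_j}f(sV_j)<N|S_j|$. For each $j$ put $\lfloor\sum_{s\in S_j}f(sV_j)\rfloor$ of the sets
$sV_j\times\{i\}$ into $P$. The error is at most $\max_j|S_j|^{-1}$.
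\end{proof}

\subsection{The crossed product of the Cantor system}\label{base}
Put $B=\C(Z)\rtimes G$, with unitaries $u_g$ satisfying $u_gfu_g^*=f\circ g^{-1}$. A transport is implemented by a
partial isometry in a matrix algebra over $B$. The algebra $B$ is simple, separable and nuclear, satisfies the UCT
\cite{Tu}, has tracial state space $M(Z)$, and is $\mathcal{Z}$-stable (\cite{GL}, \cite{Ke}). By \cite{R2} it has
stable rank one, and $p\precsim q$ whenever $p,q$ are projections over $B$ with $\mu(p)<\mu(q)$ for all $\mu$.
Lemma \ref{match}(ii) shows that $\K_0(B)$ has dense image in the continuous affine functions on $M(Z)$, so $B$ has
real rank zero, again by \cite{R2}.

Every state on $\K_0(B)$ comes from a trace (\cite{BR}, \cite{Ha}), and measures are determined by clopen sets. We
may therefore identify $M(Z)$ with the state space of $\K_0(B)$. The classification theorem cited in the introduction
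then has the following consequence.

\begin{thms}\label{class}
If $B$ and $B'$ are two such crossed products, possibly by different groups, then every isomorphism of
$(\K_0,\K_0^+,[1],\K_1)$ is induced by a $*$-isomorphism $B\to B'$.
\end{thms}

\begin{lms}\label{path}
Let $e\in B$ be a projection and $v\in eBe$ a partial isometry with $v^*v\ne e$. There is a unitary $U\in eBe$ with
$Uv^*v=v$ which is joined to $e$ by a $4$-Lipschitz path $[0,1]\to\mathcal{U}(eBe)$.
\end{lms}

\begin{proof}
Cancellation extends $v$ to a unitary. In every non-zero corner of $B$, the group of components of the unitary
group maps isomorphically onto $\K_1(B)$ \cite{Ri}. So we can modify the extension on $e-v^*v$ to bring it into the
identity component. It is then a limit of unitaries with finite spectrum \cite{Li}, which gives a path of length
less than $4$.
\end{proof}

\subsection{Comparison}
We write $\precsim$ for Cuntz subequivalence and $d_\tau(a)=\lim_n\tau(a^{1/n})$. If $\|a-b\|<\epsilon$, then
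$(a-\epsilon)_+\precsim b$. The {\it radius of comparison} $\rc(A)$ of a simple unital nuclear stably finite algebra
is the infimum of the $r>0$ such that $a\precsim b$ whenever $a,b\in\M_\infty(A)_+$ satisfy $d_\tau(a)+r<d_\tau(b)$
for all $\tau\in\mathrm{T}(A)$. We need the following theorem of Toms.

\begin{thms}[{\cite[Theorem 4.6]{To3}}]\label{toms}
Let $Y$ be a compact metrisable space of dimension at most $d$, and let $a,b\in\M_\infty(\C(Y))_+$ satisfy
$\rank a(y)+d/2\le\rank b(y)$ for all $y\in Y$. Then $a\precsim b$.
\end{thms}

\section{Cubical systems and the main result}

\subsection{Cubical systems}
Let $G$ act on $Z\times[0,1]^{G\times[m]}$ by $s(z,\omega)=(sz,s\omega)$, where $(s\omega)(g,i)=\omega(gs,i)$.

\begin{dfs}
A {\it cubical system} over $Z$ is a minimal closed invariant subset $X$ of $Z\times[0,1]^{G\times[m]}$, for some
$m\in\mathbb{N}$, whose fibre over each $z\in Z$ is a product $\prod_{(g,i)}I_{g,i}(z)$ in which every factor is
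either a point or the whole of $[0,1]$.
\end{dfs}

Invariance gives $I_{g,i}(z)=I_{e,i}(gz)$. The set of {\it holes}
\[
H=\{(z,i)\in Z\times[m]: I_{e,i}(z)=[0,1]\}
\]
is closed. Off $H$ we have $I_{e,i}(z)=\{t(z,i)\}$, and the function $t$ is continuous since its graph is closed. Thus
\begin{equation}\label{X}
X=\{(z,\omega):\omega(g,i)=t(gz,i)\text{ whenever }(gz,i)\notin H\}.
\end{equation}
Define $h:M(Z)\to[0,m]$ by $h(\mu)=\mu(H)$. We call $X$ {\it regular} if $h$ is continuous. This is automatic when
$Z$ has finitely many ergodic measures.

Put $A=\C(X)\rtimes G$. This is a simple unital separable nuclear C$^*$-algebra. It is generated by $B$ and the
coordinate functions $x_i(z,\omega)=\omega(e,i)$. Fix clopen sets $H^n$ decreasing to $H$, and put
\[
\gamma_n=\bm(H^n\setminus H).
\]
If $X$ is regular, then $\gamma_n\to0$ by Dini's theorem.

\begin{lms}\label{basic}
\begin{enumerate}
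\item[(i)] The points of $X$ which are alone in their fibre over $Z$ form a dense $G_\delta$ set.
\item[(ii)] The inclusion $B\subseteq A$ induces isomorphisms of Murray--von Neumann semigroups and of $\K_1$-groups.
\end{enumerate}
\end{lms}

\begin{proof}
(i) Suppose that $H$ contained a non-empty clopen set $O\times\{i\}$. The points of $X$ with $\omega(g,i)=0$ whenever
$gz\in O$ would form a non-empty proper closed invariant subset. So $H$ is nowhere dense, and the $z$ whose orbits
miss every $H_i$ form a non-empty invariant $G_\delta$ set. Its preimage in $X$ is dense by minimality.

(ii) Define $X^n$ by \eqref{X} with $H^n$ in place of $H$. Then $X=\bigcap X^n$ and $A=\lim\C(X^n)\rtimes G$. Scaling
the free coordinates to zero deforms $X^n$ equivariantly onto a copy of $Z$, so each inclusion
$B\to\C(X^n)\rtimes G$ is a homotopy equivalence.
\end{proof}

We may therefore regard $h$ as a function on the state space of $\K_0(A)$.

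\subsection{The main theorem}

\begin{thms}\label{main}
Let $X$ and $X'$ be regular cubical systems for countably infinite amenable groups $G$ and $G'$, with crossed
products $A$ and $A'$. For an isomorphism
\[
\kappa:(\K_0(A),\K_0(A)^+,[1_A],\K_1(A))\to(\K_0(A'),\K_0(A')^+,[1_{A'}],\K_1(A'))
\]
the following are equivalent:
\begin{enumerate}
\item[(i)] $\kappa$ is induced by a $*$-isomorphism $A\to A'$;
\item[(ii)] $h'(\mu')=h(\mu'\circ\kappa)$ for every state $\mu'$ on $\K_0(A')$.
\end{enumerate}
One has $\rc(A)=\frac12\max h$. Moreover, over any free minimal Cantor $G$-system $Z$, every continuous affine
function $h\ge0$ on $M(Z)$ comes from a cubical system.
\end{thms}

\begin{cors}\label{ue}
Crossed products of cubical systems over uniquely ergodic Cantor systems are classified by
$(\K_0,\K_0^+,[1],\K_1)$ and the radius of comparison.
\end{cors}

\begin{cors}
For a regular cubical system the following are equivalent: $A$ is $\mathcal{Z}$-stable; $A$ has strict comparison;
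$h=0$; $A\cong B$.
\end{cors}

\begin{proof}
The first condition implies the second by \cite{R2}, and the second gives $\rc(A)=0$, whence $h=0$. If $h=0$, apply
the theorem with $X'=Z\times\{0\}$. Finally, $B$ is $\mathcal{Z}$-stable.
\end{proof}

\begin{remss}
$\bullet$ The usual computation (cf.\ \cite{LW}) shows that $\max h$ is the mean dimension of $X$, although we do
not use this. Corollary \ref{ue} then says that, over a fixed uniquely ergodic base, the mean dimension alone
determines the algebra. This resembles Ornstein's classification of Bernoulli shifts by entropy.

\vspace{1mm}\noindent
$\bullet$ The tracial state space of $A$ is in general much larger than $M(Z)$. It is not a part of the invariant, and
the theorem shows that it is determined by the rest.

\vspace{1mm}\noindent
$\bullet$ The substance of the theorem is the implication (ii)$\Rightarrow$(i). The computation of $h$ from
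comparison follows known lines (\cite{V}, \cite{GK}, \cite{HP}, \cite{Niu}, \cite{EN}).
\end{remss}

\section{Homotopies of small support}

We show here that a homotopy supported on a set of small measure can be replaced by a unitary conjugation. Shifting
a direct sum along a homotopy is a device of Voiculescu \cite{Vo} and Dadarlat \cite{Da}. Absorbing the added
summands within a small ideal follows the pattern of \cite{DE} and \cite{Sc}, and Lemma \ref{absorb} is a version of
the excision of Matui and Sato \cite{MS}. Comparison is not available in $A$, and we use only the comparison of
clopen subsets of $Z$.

\subsection{Absorption}
Regard $A$ as the constant sequences in $A_\infty=\ell^\infty(A)/c_0(A)$. Let $\mathcal{N}$ be the set of projections
$(1_{P_n})_n\in A_\infty$ with $P_n\subseteq Z$ clopen and $\bm(P_n)\to0$. It is closed under finite suprema and
under conjugation by the $u_g$. Put
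\[
\mathcal{J}=\overline{\bigcup_{q\in\mathcal{N}}qA_\infty q}.
\]
Since $\mathcal{N}$ commutes with $\C(X)$, the C$^*$-algebra $\mathcal{J}$ is an ideal of $A+\mathcal{J}$, with
approximate unit $\mathcal{N}$. We write $q$ also for $q\otimes1_k$.

\begin{lms}\label{absorb}
Let $\rho:A\to\M_k(A+\mathcal{J})$ be a unital $*$-homomorphism and $q\in\mathcal{N}$. For every finite set
$\mathcal{F}\subseteq A$ and $\epsilon>0$ there is a row $r\in\M_{1,k}(A_\infty)$ with
\[
r^*r=q\otimes 1_k,\qquad qr=0,\qquad\|r^*ar-q\rho(a)q\|<\epsilon\quad(a\in\mathcal{F}).
\]
\end{lms}

\begin{proof}
It is enough to obtain the last two conditions with $r=rq$ and $1\in\mathcal{F}$, for we can then pass to the polar
part of $r$. We may also assume that $\mathcal{F}$ consists of contractions $fu_g$, with $f\in\C(X)$ and $g$ in a
finite set $K\ni e$.

Choose a finite $F\subseteq G$ with $|F\cap g^{-1}F|>(1-\epsilon/4)|F|$ for $g\in K$. Choose a finite partition of
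unity $(\varphi_\alpha)$ on $X$ and points $\xi_\alpha$ such that
\begin{equation}\label{osc}
|f(s\xi)-f(s\xi_\alpha)|<\epsilon/4\qquad(s\in F,\ fu_g\in\mathcal{F})
\end{equation}
on the support of $\varphi_\alpha$. By Lemma \ref{basic}(i), and because $X$ has no isolated points, we can take the
$\xi_\alpha$ alone in their fibres and in distinct orbits. Their images in $Z$ then have clopen neighbourhoods
$O_\alpha$ such that \eqref{osc} holds for all $\xi$ over $O_\alpha$, and the sets $sO_\alpha$, for $s\in KF$ and
all $\alpha$, are pairwise disjoint.

Put $c_{\alpha,s}=|F|^{-1/2}\varphi_\alpha^{1/2}u_s^*$ for $s\in F$. Then $\sum c_{\alpha,s}^*c_{\alpha,s}=1$, and for
$a=fu_g\in\mathcal{F}$ the element
\[
\tilde a=\sum_\alpha\sum_{s\in F\cap g^{-1}F}f(gs\xi_\alpha)\,c_{\alpha,gs}^*c_{\alpha,s}
=\frac1{|F|}\sum_{s\in F\cap g^{-1}F}\sum_\alpha f(gs\xi_\alpha)\,(\varphi_\alpha\circ(gs)^{-1})\,u_g
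\]
satisfies $\|a-\tilde a\|<\epsilon/2$.

Write $q=(1_{P_n})$ and let $q'=(1_{P'_n})\in\mathcal{N}$. For large $n$ we have
$k\mu(P'_n)<\mu(O_\alpha\setminus F^{-1}P_n)$ for all $\mu$. Lemma \ref{match}(i) gives rows
$w_\alpha\in\M_{1,k}(A_\infty)$ with
\[
w_\alpha^*w_\alpha=q'\otimes1_k,\qquad 1_{O_\alpha}w_\alpha=w_\alpha,\qquad qu_sw_\alpha=0\quad(s\in F).
\]
Put $r=\sum_{\alpha,s}u_sw_\alpha\rho(c_{\alpha,s})q$, so that $qr=0$. In $r^*ar$ only the terms with indices
$(\alpha,gs)$ on the left and $(\alpha,s)$ on the right survive. Replacing $f$ by $f(gs\xi_\alpha)$ in these terms
changes the sum by at most $\epsilon/4$, since the column $(w_\alpha\rho(c_{\alpha,s})q)_{\alpha,s}$ is a contraction.
The resulting sum is
\[
\sum_\alpha\sum_{s\in F\cap g^{-1}F}f(gs\xi_\alpha)\,q\rho(c_{\alpha,gs})^*q'\rho(c_{\alpha,s})q,
\]
which tends to $q\rho(\tilde a)q$ as $q'$ increases in $\mathcal{N}$.
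\end{proof}

\begin{props}\label{small}
Let $\phi_t:A\to A_\infty$, $t\in[0,1]$, be a point-norm continuous path of unital $*$-homomorphisms with
$\phi_0(a)=a$ and $\phi_t(a)-a\in\mathcal{J}$ for all $a$ and $t$. Then $\phi_1$ is approximately unitarily
equivalent to $\phi_0$.
\end{props}

\begin{proof}
Let $\mathcal{F}\subseteq A$ be a finite self-adjoint set and $\epsilon>0$. All estimates below are for
$a\in\mathcal{F}$. Choose $0=t_0<\cdots<t_k=1$ with $\|\phi_{t_l}(a)-\phi_{t_{l-1}}(a)\|<\epsilon$, and put
\[
\rho=\phi_{t_1}\oplus\cdots\oplus\phi_{t_k},\qquad\Phi_0=\phi_0\oplus\rho,\qquad\Phi_1=\phi_1\oplus\rho.
\]
A cyclic permutation matrix $\sigma\in\M_{k+1}$ satisfies $\|\sigma\Phi_0(a)\sigma^*-\Phi_1(a)\|<\epsilon$. Write
$\sigma=\exp(iT)$ with $T=T^*$, and put $w=\exp(iT\otimes f)$, where $f$ runs through a quasicentral approximate unit
for $\mathcal{J}$ in the convex hull of $\mathcal{N}$ \cite{Ar}. Then $w$ asymptotically commutes with $a\otimes1_{k+1}$,
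and $wdw^*\to\sigma d\sigma^*$ for $d=\Phi_0(a)-a\otimes1_{k+1}\in\M_{k+1}(\mathcal{J})$. So we can fix $f$ with
\[
\|w\Phi_0(a)-\Phi_1(a)w\|<\epsilon.
\]
Put $d_a=a-\phi_1(a)$. Choose $q\in\mathcal{N}$ with $qf=f$ and $\|d_a-qd_aq\|<\epsilon$. Note that $w-1=q(w-1)q$.

Next choose $q'\ge q$ in $\mathcal{N}$ so that $(1-q')\Phi_l(a)q$ is very small for $l=0,1$. Apply Lemma \ref{absorb}
to $q'$, to the elements $a$ and $a^*a$, and to a very small tolerance, obtaining $r$. On expanding
\[
q(ar-r\rho(a))^*(ar-r\rho(a))q
\]
we find four terms, each close up to sign to $q\rho(a^*a)q$, and the signs cancel. So $(ar-r\rho(a))q$ can be made as
small as we like. Also $\|d_ar\|<\epsilon$, since $qr=0$. The row $R=(q',r)$ therefore satisfies
$R^*R=q'\otimes1_{k+1}$ and, with suitable choices,
\[
\|(\phi_l(a)R-R\Phi_l(a))q\|<2\epsilon\qquad(l=0,1).
\]
The element $U=1+R(w-1)R^*$ is unitary, and
\[
Ua-\phi_1(a)U=d_a+R(w-1)R^*a-\phi_1(a)R(w-1)R^*.
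\]
The three terms are within $2\epsilon$, $4\epsilon$ and $4\epsilon$, respectively, of
\[
R(\Phi_0(a)-\Phi_1(a))R^*,\qquad R(w-1)\Phi_0(a)R^*,\qquad -R\Phi_1(a)(w-1)R^*.
\]
These add up to $R(w\Phi_0(a)-\Phi_1(a)w)R^*$. Hence $\|Ua-\phi_1(a)U\|<11\epsilon$.
\end{proof}

\subsection{Generators and relations}
Fix increasing finite symmetric sets $K_n\ni e$ with union $G$, and successively finer clopen partitions
$\mathcal{Q}_n$ generating the topology of $Z$. Let $C$ be a C$^*$-algebra containing $B$ unitally. An
{\it $n$-solution} in $C$ is a tuple $y=(y_1,\ldots,y_m)$ of positive contractions such that, for all $i,i'\in[m]$:
\begin{enumerate}
\item[(R1)] $y_i$ commutes with $1_Q$ for $Q\in\mathcal{Q}_n$;
\item[(R2)] $y_i$ commutes with $u_gy_{i'}u_g^*$ for $g\in K_n$;
\item[(R3)] $\|(y_i-t(\,\cdot\,,i))1_{Z\setminus H^n_i}\|\le1/n$.
\end{enumerate}
Let $D$ be the universal C$^*$-algebra generated by a unital copy of $B$ and positive contractions $x_1,\ldots,x_m$.
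Let $D_n$ be its universal quotient in which $x$ is an $n$-solution. Then
\[
A=\lim_{n\to\infty}D_n.
\]
Indeed, in the limit $\C(Z)$ and the translates of the $x_i$ generate a commutative $G$-invariant algebra whose
spectrum lies in $X$ by \eqref{X}. This gives an inverse to the canonical map onto $A$. We write $\pi_y:D\to C$ for
the $*$-homomorphism which fixes $B$ and sends $x$ to $y$. In particular $\pi_x:D\to A$ is the quotient map.

\begin{cors}\label{unique}
For every finite $\mathcal{F}\subseteq D$ and $\epsilon>0$ there are $n_0$ and $\delta>0$ with the following property.
Let $n\ge n_0$, and let $y^0,y^1,y^2$ be tuples in $A$ such that:
\begin{enumerate}
\item[(i)] the segments $[y^0,y^1]$ and $[y^1,y^2]$ consist of $n$-solutions;
\item[(ii)] $\|y^0_i-x_i\|\le1/n$ for all $i$;
\item[(iii)] all the differences $y^l_i-y^0_i$ lie in $1_PA1_P$, where $P\subseteq Z$ is clopen and $\bm(P)<\delta$.
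\end{enumerate}
Then some unitary $U\in A$ satisfies $\|U^*\pi_{y^2}(a)U-\pi_x(a)\|<\epsilon$ for $a\in\mathcal{F}$.
\end{cors}

\begin{proof}
Otherwise take a sequence of counterexamples with $n\to\infty$ and $\bm(P)\to0$. The segments give a Lipschitz path
of tuples in $A_\infty$ which starts at $x$, is constant modulo $\mathcal{J}$, and satisfies the relations for every
$n$. It defines a path $\phi_t$ as in Proposition \ref{small}. Unitaries in $A_\infty$ lift to sequences of unitaries,
so we have a contradiction.
\end{proof}

\section{The isomorphism theorem}

Assume condition (ii) of Theorem \ref{main}. By Theorem \ref{class} and Lemma \ref{basic}, $\kappa$ is induced by an
isomorphism $B\to B'$, and we use it to identify these algebras. So $B$ contains both $\C(Z)$ with the $u_g$, and
$\C(Z')$ with the $u'_g$. A trace on $B$ gives a measure on $Z$ and a measure on $Z'$. We call both of them $\mu$,
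and our hypothesis reads
\begin{equation}\label{same}
\mu(H)=\mu(H')\qquad\text{for all }\mu.
\end{equation}
Objects attached to $X'$ carry a prime. The situation is symmetric in $X$ and $X'$.

\subsection{Solutions carried by a castle}
A {\it site} of a castle $(V_j,S_j)$ in $Z$ is a set $sV_j\times\{i\}\subseteq Z\times[m]$, which we label by
$(j,s,i)$. Call the castle {\it $n$-fine} if its levels refine $\mathcal{Q}_n$, every site is contained in $H^n$ or
disjoint from it, and $t$ varies by at most $1/n$ on each site of the second kind. A site is {\it live} if it is
contained in $H^n$ and $K_n^ns\subseteq S_j$. Let $L_j$ be the set of labels of live sites in the $j$th tower.

To a site $\sigma$ which is not live we assign a number $c_\sigma$. It is zero if the site lies in $H^n$, and is a
value of $t$ on the site otherwise. Suppose that $C\supseteq B$ unitally, and that for each $j$ we are given commuting
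positive contractions $b_\sigma\in1_{V_j}C1_{V_j}$, $\sigma\in L_j$. Put $b_\sigma=c_\sigma1_{V_j}$ at the other
sites, and define the {\it tuple with entries $b_\sigma$} by
\[
y_i=\sum_j\sum_{s\in S_j}u_s\,b_{(j,s,i)}\,u_s^*.
\]

\begin{lms}\label{castle}
This tuple is an $n$-solution. Suppose further that $U_j\in1_{V_j}B1_{V_j}$ are unitaries joined to $1_{V_j}$ by
$4$-Lipschitz paths. Then there is a unitary $U\in B$ which commutes with $1_Q$ for $Q\in\mathcal{Q}_n$, satisfies
$\|[U,u_g]\|\le4/n$ for $g\in K_n$, and is such that $U^*yU$ is the tuple with entries $U_j^*b_\sigma U_j$.
\end{lms}

\begin{proof}
(R1) and (R3) are immediate. Write $y_i=\ell_i+f_i$, where $\ell_i$ is the sum over the live sites and
$f_i\in\C(Z)$ is constant on levels. For $g\in K_n$, conjugation by $u_g$ moves each term of $\ell_{i'}$ to another
level of the same tower. So $u_g\ell_{i'}u_g^*$ commutes with $\ell_i$ and $f_i$. The function $f_{i'}\circ g^{-1}$
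commutes with $f_i$, and also with $\ell_i$, since it is constant on every level carrying a live site. This proves (R2).

For the second claim we use Berg's technique (\cite{Be}, \cite{Pu}). For $s\in S_j$ put
\begin{equation}\label{depth}
\lambda_j(s)=\tfrac1n\max\{0\le r\le n:K_n^rs\subseteq S_j\}.
\end{equation}
Let $U_j(\,\cdot\,)$ be the path from $1_{V_j}$ to $U_j$, and set $U=\sum_{j,s}u_sU_j(\lambda_j(s))u_s^*$. Let
$g\in K_n$. If $\lambda_j(s)>0$, then $g^{\pm1}s\in S_j$. If $s,gs\in S_j$, then $|\lambda_j(gs)-\lambda_j(s)|\le1/n$.
Hence $u_g(U-1)u_g^*-(U-1)$ is block diagonal with respect to the levels, with blocks of norm at most $4/n$.
Finally, $\lambda_j=1$ at live sites and the other entries are scalar.
\end{proof}

\subsection{Codes}
Let $\theta$ be a transport from a subset of $Z'\times\Sigma$ into $Z'\times[m']$. For $\sigma\in\Sigma$ put
\[
x'[\theta,\sigma]=\sum1_P\,(u'_g)^*x'_i\,u'_g,
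\]
where the sum is over the pieces $P\times\{\sigma\}$ of $\theta$, and $\theta(z,\sigma)=(gz,i)$ on the piece. Thus
$x'[\theta,\sigma]$ reads the coordinate to which $\theta$ points. These elements are commuting positive contractions
in $D'_l$ for all large $l$, since only finitely many relations are needed to check this.

Put $\eta_n=\gamma_n+1/n$, so that $\eta_n\to0$.

\begin{dfs}
An {\it $n$-code for $X$ in $X'$} consists of:
\begin{enumerate}
\item[(i)] an $n$-fine castle $(V_j,S_j)$ in $Z$;
\item[(ii)] clopen sets $V_j^\sharp\subseteq Z'$ and partial isometries $v_j\in B$ with $v_j^*v_j=1_{V_j^\sharp}$ and
$v_jv_j^*\le1_{V_j}$;
\item[(iii)] a transport $\theta$ from a subset of $\bigsqcup_jV_j^\sharp\times L_j$ into $Z'\times[m']$ such that
\begin{equation}\label{defect}
\mu(H'\cap\ran\theta)>\mu(H^n)-\eta_n\qquad\text{for all }\mu.
\end{equation}
\end{enumerate}
\end{dfs}

By Lemma \ref{castle}, the tuple with entries $v_jx'[\theta,\sigma]v_j^*$, $\sigma\in L_j$, defines for all large $l$ a
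$*$-homomorphism
\[
\Psi:D_n\to D'_l
\]
which fixes $B$. We refer to $\Psi$ itself as the code. The next proposition says that a code has an approximate left
inverse which is a code of any desired quality.

\begin{props}\label{step}
Codes exist for every $n$. For every finite $\mathcal{F}\subseteq D$ and $\epsilon>0$ there is
$n(\mathcal{F},\epsilon)$ such that the following holds. If $n\ge n(\mathcal{F},\epsilon)$ and $\Psi$ is an $n$-code for
$X$ in $X'$, then for every sufficiently large $l$ there are an $l$-code $\Psi'$ for $X'$ in $X$ and a unitary
$U\in A$ such that, in $A$,
\[
\|U^*\Psi'\Psi(a)U-\pi_x(a)\|<\epsilon\qquad(a\in\mathcal{F}).
\]
\end{props}

\begin{proof}
Let $\Psi$ be given by the data above. Take $l\ge2$ so large that $\Psi$ maps into $D'_l$ and $K'_l$ contains all the
group elements occurring in $\theta$. Put $\beta=\frac15\min\{\eta_n,1/l\}$. Inequalities involving $\mu$ are
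meant for all $\mu$.

\vspace{1mm}\noindent
{\it Step 1: the castle.} Choose an $l$-fine castle $(W_k,T_k)$ in $Z'$ whose levels refine the sets $V_j^\sharp$,
the pieces of $\theta$ and their images. Let $L'_k$ label its live sites. We take the shapes so invariant that the
live sites cover $H'^{\,l}$ up to a set with $\bm<\beta$. By Lemma \ref{match}(ii) there are clopen sets
$W_k^\sharp\subseteq Z$ with
\[
\mu(W_k^\sharp)<\mu(W_k),\qquad\sum_k|L'_k|\,(\mu(W_k)-\mu(W_k^\sharp))<\beta.
\]
Choose partial isometries $w_k\in B$ with $w_k^*w_k=1_{W_k^\sharp}$ and $w_kw_k^*\le1_{W_k}$. Put
$\Omega=\bigsqcup_kW_k^\sharp\times L'_k$, and fix $N\ge n$ with $\gamma_N<\beta$. By \eqref{same},
\begin{equation}\label{room}
\mu(\Omega)>\mu(H')-2\beta>\mu(H^N)-3\beta.
\end{equation}

\vspace{1mm}\noindent
{\it Step 2: the transport.} Let
\[
\Lambda_j=\{(k,r): r\in T_k,\ rW_k\subseteq V_j^\sharp,\ K'_lr\subseteq T_k\}.
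\]
Then $\sum_{(k,r)\in\Lambda_j}\mu(W_k^\sharp)<\mu(V_j)$. By Lemma \ref{match}(i) there are transports
$\chi_{j,k,r}:W_k^\sharp\to V_j$, $(k,r)\in\Lambda_j$, whose ranges $O_{j,k,r}$ are disjoint and do not cover $V_j$.

Consider a live site $\sigma'=(k,r',i')$ contained in $\ran\theta$. It is the image under $\theta$ of a set
$rW_k\times\{\sigma\}$, where $\sigma=(j,s,i)\in L_j$ and $r'=gr$ with $g\in K'_l$. As $\sigma'$ is live and $l\ge2$,
we have $(k,r)\in\Lambda_j$. Define
\begin{equation}\label{back}
\theta_0(z,\sigma')=(s\chi_{j,k,r}(z),\,i)\qquad(z\in W_k^\sharp).
\end{equation}
The right hand side determines $(j,s,i)$ and then $(k,r,z)$. So $\theta_0$ is a transport from a subset of $\Omega$
into the union of the live sites of the first castle. By Step 1 and \eqref{defect},
\[
\mu(\ran\theta_0)>\mu(H'\cap\ran\theta)-2\beta>\mu(H^n)-\eta_n-2\beta.
\]
Put $\Gamma=H^N\cap\ran\theta_0$. Since $\bm(H^n\setminus H^N)\le\gamma_n$, we get
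\begin{equation}\label{bad}
\bm(H^n\setminus\Gamma)\le3\eta_n.
\end{equation}

By \eqref{room} and Lemma \ref{match}(i), we can transport $H^N\setminus\Gamma$, apart from a set with $\bm\le3\beta$,
into $\Omega\setminus\theta_0^{-1}(\Gamma)$. Let $\theta'$ be the union of the inverse of this transport and the
restriction of $\theta_0$ to $\theta_0^{-1}(\Gamma)$. Then
\[
\mu(H\cap\ran\theta')\ge\mu(H)-3\beta\ge\mu(H'^{\,l})-\gamma'_l-3\beta>\mu(H'^{\,l})-\eta'_l.
\]
We have constructed an $l$-code $\Psi'$. The same construction with $\theta_0$ empty and $\beta=1/(5l)$ needs no
$\Psi$ and works for every $l$. By symmetry, this proves the first assertion.

\vspace{1mm}\noindent
{\it Step 3: the composition.} In $A$, the tuple $\Psi'\Psi(x)$ is carried by the first castle, with entries
\[
b_\sigma=v_j\Psi'(x'[\theta,\sigma])v_j^*\qquad(\sigma\in L_j).
\]
Let $\nu_{j,k,r}\in B$ be the partial isometry implementing $\chi_{j,k,r}$, and put
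\[
e_{j,k,r}=v_j\,u'_r\,w_k\,\nu_{j,k,r}^*\qquad((k,r)\in\Lambda_j).
\]
For fixed $j$ these are partial isometries with source projections $1_{O_{j,k,r}}$ and orthogonal range projections
under $1_{V_j}$. Extend their sum to a unitary $U_j\in1_{V_j}B1_{V_j}$ by Lemma \ref{path}.

Fix $\sigma=(j,s,i)\in L_j$ and $(k,r)\in\Lambda_j$. We claim that
\begin{equation}\label{diag}
\Psi'(x'[\theta,\sigma])\,u'_rw_k=u'_rw_k\,f\qquad\text{for some }f\in\C(X)1_{W_k^\sharp}.
\end{equation}
If $rW_k\times\{\sigma\}$ misses the domain of $\theta$, take $f=0$. Otherwise $\theta$ maps this set onto a site
$\sigma'=(k,gr,i')$ of the same tower. The left side of \eqref{diag} is then $u'_rb'_{\sigma'}w_k$, where
$b'_{\sigma'}$ is the entry of $\Psi'(x')$ at $\sigma'$. So we may take $f=x[\theta',\sigma']$ if $\sigma'$ is live,
and $f=c_{\sigma'}1_{W_k^\sharp}$ if it is not. This proves the claim. It follows that
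\begin{equation}\label{diag2}
U_j^*b_\sigma U_j\,1_{O_{j,k,r}}=\nu_{j,k,r}\,f\,\nu_{j,k,r}^*\in\C(X)1_{O_{j,k,r}}.
\end{equation}
By \eqref{back}, this function agrees with $u_s^*x_iu_s$ over $O_{j,k,r}\cap s^{-1}\Gamma_i$.

Let $y^2$ be the tuple with entries $U_j^*b_\sigma U_j$. Define $y^0_i,y^1_i\in\C(X)$ as follows. On a site outside
$H^n$ both are equal to the constant assigned to the site. Over $H^n_i$ we put $y^0_i=x_i$ and $y^1_i=x_i1_{\Gamma_i}$.
Then $\|y^0_i-x_i\|\le1/n$, and the segment $[y^0,y^1]$ consists of $n$-solutions in $\C(X)$.

The tuple $y^1$ is carried by the first castle, and its live entries are functions supported over the sets
$O_{j,k,r}$. By \eqref{diag2} they commute with the entries of $y^2$. Lemma \ref{castle} shows that $[y^1,y^2]$ also
consists of $n$-solutions. We have seen that $y^2_i1_{\Gamma_i}=x_i1_{\Gamma_i}$. Hence all the differences between
the three tuples lie in $1_PA1_P$, where $P$ is the projection of $H^n\setminus\Gamma$ to $Z$. By \eqref{bad},
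$\bm(P)\le3\eta_n$.

For $n$ large, depending only on $\mathcal{F}$ and $\epsilon$, Corollary \ref{unique} shows that $\pi_{y^2}$ is
unitarily equivalent to $\pi_x$ to within $\epsilon/2$ on $\mathcal{F}$. Lemma \ref{castle} provides a unitary which
conjugates $\Psi'\Psi(x)$ to $y^2$, fixes $1_Q$ for $Q\in\mathcal{Q}_n$, and moves $u_g$ by at most $4/n$ for
$g\in K_n$. Approximating $\mathcal{F}$ by polynomials in these generators, we see that it conjugates $\Psi'\Psi$ to
within $\epsilon/2$ of $\pi_{y^2}$ on $\mathcal{F}$, again for $n$ large depending only on $\mathcal{F}$ and $\epsilon$.
\end{proof}

\subsection{Intertwining}

\begin{proof}[Proof of Theorem \ref{main}, {\rm(ii)}$\Rightarrow${\rm(i)}]
Fix dense sequences in $D$ and $D'$. Suppose that we have a finite set $\mathcal{F}_j\subseteq D$, an integer
$n_j\ge n(\mathcal{F}_j,2^{-j})$, and a map $\alpha_j:D_{n_j}\to D'_{l}$ which is an $n_j$-code $\Psi_j$ followed by an
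inner automorphism. For $j=1$ these exist by Proposition \ref{step}.

Choose a finite set $\mathcal{F}'_j\subseteq D'$ containing the sets $\mathcal{F}'_i$ for $i<j$, the first $j$ terms
of the dense sequence, and lifts of the elements of $\alpha_j(\mathcal{F}_j)$. Apply Proposition \ref{step} to $\Psi_j$
with an integer $l_j>l$ which also exceeds $j$ and the number $n'(\mathcal{F}'_j,2^{-j})$ provided by that proposition
with $X$ and $X'$ interchanged. We get an $l_j$-code $\Psi'_j$, and $\Psi'_j\alpha_j$ differs from $\Psi'_j\Psi_j$ by
an inner automorphism. Unitaries in $A$ are limits of images of unitaries in the $D_k$. Thus, for some large $k$,
there is a map $\alpha'_j:D'_{l_j}\to D_k$, equal to $\Psi'_j$ followed by an inner automorphism, such that
\[
\|\alpha'_j\alpha_j(a)-a\|<2^{-j}\quad\text{in }D_k\qquad(a\in\mathcal{F}_j).
\]
Now repeat the argument with $X$ and $X'$ interchanged to get $\mathcal{F}_{j+1}$, $n_{j+1}$ and $\alpha_{j+1}$.

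This is an approximate intertwining in Elliott's sense, so it induces an isomorphism $\alpha:A\to A'$
\cite[Proposition 2.3.2]{R1}. Codes fix $B$, so $\alpha|_B$ is a pointwise limit of unitary conjugates of the
inclusion $B\subseteq A'$. By Lemma \ref{basic}(ii), $\alpha$ induces $\kappa$.
\end{proof}

\section{Mean dimension and comparison}

Let $X$ be a regular cubical system. For $\tau\in\mathrm{T}(A)$ we write $\mu_\tau$ for the induced measure on $Z$.

\begin{props}\label{upper}
If $a,b\in\M_N(A)_+$ satisfy $d_\tau(a)+\frac12h(\mu_\tau)<d_\tau(b)$ for all $\tau\in\mathrm{T}(A)$, then
$a\precsim b$.
\end{props}

\begin{proof}
Let $f_\epsilon$ be zero on $[0,\epsilon/2]$, one on $[\epsilon,\infty)$ and linear in between. Fix $\epsilon>0$. By
compactness of $\mathrm{T}(A)$ and continuity of $h$, there are $\delta>0$, $n\in\mathbb{N}$ and a non-empty clopen set
$P\subseteq Z$ such that
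\begin{equation}\label{gap}
\tau(f_\epsilon(a))+\tfrac12\mu_\tau(H^n)+\mu_\tau(P)<\tau(f_\delta(b))\qquad(\tau\in\mathrm{T}(A)).
\end{equation}
Choose positive $a_0,b_0$ which still satisfy \eqref{gap}, with $\|a-a_0\|<\epsilon$ and $\|b-b_0\|<\delta/2$. We
can take them of the form $\sum_{g\in K}c_gu_g$, with $K\ni e$ finite and symmetric, where the entries of $c_g$ are
polynomials in locally constant functions on $Z$ and in the $K$-translates of the $x_i1_{H^n_i}$.

Take a castle on whose levels these locally constant functions, $1_P$ and the $1_{H^n_i}$ are constant. Let $d_j$ be
the number of sites of the $j$th tower in $H^n$. The matrix units $u_s1_{V_j}u_{s'}^*$ and the coordinates at
these sites generate a subalgebra
\[
E\cong\bigoplus_j\M_{|S_j|}(\C(Y_j)),\qquad Y_j\subseteq[0,1]^{d_j}\text{ compact}.
\]
Define $\lambda\in\C(Z)$ on the levels by \eqref{depth}, with $K$ and an integer $R$ in place of $K_n$ and $n$, and put
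$\bar\lambda=(1-\lambda^2)^{1/2}$. Then $\lambda a_0\lambda$ and $\lambda b_0\lambda$ lie in $\M_N(E)$. Fix $R$ so
large that, whatever the castle,
\[
\|a_0-\lambda a_0\lambda-\bar\lambda a_0\bar\lambda\|<\epsilon.
\]

Now let the shapes become more and more invariant. The support of $\bar\lambda$ becomes uniformly small in measure,
so eventually $\bar\lambda a_0\bar\lambda\precsim1_P$. Let $\mathbb{E}$ be the expectation onto $\M_N(\C(X))$, and let
$\pi_\xi$ be the representation of $\M_N(E)$ at a point $\xi\in X$ over $V_j$. For $c=a_0$ or $b_0$ and continuous $f$,
\[
\Tr f(\pi_\xi(\lambda c\lambda))=\sum_{s\in S_j}\Tr\mathbb{E}(f(c))(s\xi)+o(|S_j|)
\]
uniformly in $\xi$. Indeed, for a polynomial $f$ the diagonal terms agree whenever $K^{R+\deg f}s\subseteq S_j$.
By \eqref{gap} and the averaging principle, we eventually have
\[
\rank\pi_\xi\big((\lambda a_0\lambda-\epsilon)_+\oplus1_P\big)+d_j/2\le\rank\pi_\xi\big((\lambda b_0\lambda-\delta/2)_+\big)
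\]
for all $j$ and $\xi$. Theorem \ref{toms} gives the middle step in
\[
(a-3\epsilon)_+\precsim(\lambda a_0\lambda-\epsilon)_+\oplus1_P\precsim(\lambda b_0\lambda-\delta/2)_+\precsim b.
\]
As $\epsilon$ was arbitrary, $a\precsim b$.
\end{proof}

Call a projection $p\in\M_\infty(A)$ a {\it comparison projection} if $a\precsim b\oplus p$ for all
$a,b\in\M_\infty(A)_+$ satisfying $d_\tau(a)\le d_\tau(b)$ for every $\tau\in\mathrm{T}(A)$. The next result is
Villadsen's Chern class argument, applied along F{\o}lner sets as in \cite{GK} and \cite{HP}.

\begin{props}\label{lower}
If $p$ is a comparison projection, then $\mu([p])\ge\frac12h(\mu)$ for every $\mu\in M(Z)$.
\end{props}

\begin{proof}
By Lemmas \ref{basic}(ii) and \ref{match}(ii), $p$ is subequivalent to diagonal projections over $\C(Z)$ of only
slightly larger trace. These are again comparison projections, so we may assume that $p$ is one of them. Fix $\mu$,
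and assume as we may that $h(\mu)>0$.

Fix $l\in\mathbb{N}$. There is a complex vector bundle $\zeta$ of rank $l$ over $S^{2l}=\partial[0,1]^{2l+1}$ with
$c_l(\zeta)\ne0$. Represent the trivial bundle of rank $l$ by a constant projection, and $\zeta$ by a projection-valued
function. Extend both radially, scaling them linearly to zero at the centre of the cube. This gives positive
matrix-valued functions $a_0$ and $b_0$ on $[0,1]^{2l+1}$ which have the same rank at every point.

Let $\eta>0$ and choose $n$ with $\gamma_n<\eta$. By Lemma \ref{match} there are a clopen set $P\subseteq Z\times[m]$ with
\[
\mu(P)>\frac{h(\mu)}{2l+1}-\eta
\]
and a transport $\theta:P\times[2l+1]\to H^n$. Put
\[
a=\bigoplus_{i\in[m]}1_{P_i}\,a_0\big(x[\theta,(i,1)],\ldots,x[\theta,(i,2l+1)]\big),
\]
and define $b$ in the same way from $b_0$. These functions on $X$ have equal ranks, so $a\precsim b\oplus p$. Choose
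a matrix $v$ over the algebraic crossed product, supported in a finite set $K\ni e$, with $\|v^*(b\oplus p)v-a\|<1$.

Let $P^+$ consist of the points of $P$ all of whose $2l+1$ images under $\theta$ lie in $H$, and put
$P^-=P\setminus P^+$. Then $\mu(P^-)\le\gamma_n<\eta$. For $z\in Z$ and finite $F\subseteq G$, let $N^\pm(F)$ be the
number of pairs $(g,i)\in F\times[m]$ with $(gz,i)\in P^\pm$.

Each of the $N^+(KF)$ pairs points to $2l+1$ free coordinates in the fibre over $z$. All these coordinates are
distinct, because $\theta$ is injective and the action is free. Let each such group of coordinates range over
$S^{2l}$, and fix all the others. We obtain a subset $Y\cong(S^{2l})^{N^+(KF)}$ of the fibre.

For $\xi\in Y$ let $\pi_\xi$ be the regular representation on $\ell^2(G)$. The part of $\pi_\xi(a)$ belonging to the
$N^+(F)$ pairs over $F$ is a constant projection $q$ of rank $lN^+(F)$. The operator $\pi_\xi((b\oplus p)^{1/2}v)$ is
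injective on the range of $q$, and maps it into the part of the range of $\pi_\xi(b\oplus p)$ over $KF$. As $\xi$
varies, the latter forms a bundle over $Y$. It is the external direct sum of $N^+(KF)$ copies of $\zeta$ and a
trivial bundle of rank
\[
r\le lN^-(KF)+\sum_{g\in KF}\rank p(gz).
\]
So it has a trivial sub-bundle of rank $lN^+(F)$, with a complement of rank $lN^+(KF)+r-lN^+(F)$. By the K\"unneth
formula the Chern class of this complement in degree $2lN^+(KF)$ is non-zero. Therefore $lN^+(F)\le r$.

Integrate this inequality over $z$ with respect to $\mu$:
\[
l\,|F|\,\mu(P^+)\le|KF|\,\big(l\mu(P^-)+\mu(p)\big).
\]
Letting $F$ run through a F{\o}lner sequence gives $\mu(p)\ge l\big(h(\mu)/(2l+1)-3\eta\big)$. Now let $\eta\to0$, and
then $l\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, {\rm(i)}$\Rightarrow${\rm(ii)} and the radius of comparison]
By Proposition \ref{upper}, every projection $p$ with $\mu([p])>\frac12h(\mu)$ for all $\mu$ is a comparison
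projection. Together with Proposition \ref{lower} and Lemma \ref{match}(ii), this gives
\[
h(\mu)=2\inf\{\mu([p]):p\text{ is a comparison projection}\}.
\]
The right hand side is preserved by $*$-isomorphisms, which proves (ii).

Proposition \ref{upper} also gives $\rc(A)\le\frac12\max h$. If the inequality were strict, Lemma \ref{match}(ii) would
provide a projection all of whose traces lie strictly between the two numbers. It would be a comparison projection,
contrary to Proposition \ref{lower}.
\end{proof}

\section{The range of the invariant and examples}

It remains to prove the last assertion of Theorem \ref{main}. The freezing procedure is that of \cite{LW}; see
\cite{Do} for a version for amenable groups.

\begin{props}\label{range}
For every continuous affine $h\ge0$ on $M(Z)$ there is a cubical system over $Z$ with $\mu(H)=h(\mu)$ for all $\mu$.
\end{props}

\begin{proof}
Take $m>\max h$ and $H^0=Z\times[m]$. We construct decreasing clopen sets $H^n$, and define $t$ to be locally constant
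on each $H^{n-1}\setminus H^n$, so that $h(\mu)<\mu(H^n)<h(\mu)+1/n$ for $n\ge1$. Let $X^n$ be given by \eqref{X} with
$H^n$ in place of $H$.

Suppose that $H^{n-1}$ has been chosen. Pick a finite $1/n$-dense set of points $(z_\alpha,\omega_\alpha)$ in
$X^{n-1}$. The map $X^{n-1}\to Z$ is open, so we can take the $z_\alpha$ in distinct orbits. Choose clopen
neighbourhoods $O_\alpha$ of the $z_\alpha$ with diameter less than $1/n$, such that the sets $gO_\alpha$, $g\in K_n$,
are pairwise disjoint. We take them so small that each $gO_\alpha\times\{i\}$ either lies in $H^{n-1}$, or misses it
and has $t$ constant on it. Remove these sets from $H^{n-1}$, giving $t$ the value $\omega_\alpha(g,i)$ on
$gO_\alpha\times\{i\}$.

If the $O_\alpha$ are small enough, what is left of $H^{n-1}$ still has measure greater than $h(\mu)$ for every $\mu$.
By Lemma \ref{match} it contains a clopen set $H^n$ satisfying the required inequalities. Put $t=0$ at the points
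discarded in this last step.

Let $H=\bigcap H^n$ and $X=\bigcap X^n$. Then $\mu(H)=h(\mu)$, and the fibres of $X$ have the required form. Every
orbit in $X$ passes over each $O_\alpha$ from stage $n$, and at that moment it agrees with $\omega_\alpha$ on
$K_n\times[m]$. So every orbit is dense.
\end{proof}

We close with three families covered by Theorem \ref{main}.

\vspace{1mm}\noindent
{\it Villadsen algebras.} Consider a simple Villadsen algebra of the first type \cite{TW} whose first term is
$\C([0,1]^m)$. Suppose that its $i$th connecting map has $M_i\ge2$ eigenvalue maps, consisting of each of the $N_i$
coordinate projections once, and of point evaluations. It is the crossed product of a cubical system for
$G=\bigoplus\mathbb{Z}/M_i$ over $Z=\prod\mathbb{Z}/M_i$. The holes lie over the sequences all of whose terms label
coordinate projections, and $h=m\prod N_i/M_i$. For these algebras, Corollary \ref{ue} recovers the theorem of \cite{ELN}.

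\vspace{1mm}\noindent
{\it Subshifts of cubical shifts.} Take $G=\mathbb{Z}$ and let $Z$ be an odometer. The block constructions of the kind
used in \cite{LW} and \cite{GK} yield cubical systems when the alphabet is a cube and the position of the blocks is
recorded in $Z$. Two of the resulting crossed products are isomorphic if and only if the odometers have the same
supernatural number and the systems have the same mean dimension.

\vspace{1mm}\noindent
{\it Minimal homeomorphisms.} Every simple non-cyclic dimension group with order unit is the $\K_0$-group of a minimal
homeomorphism of the Cantor set \cite{HPS}, and $\K_1$ is then $\mathbb{Z}$. So the crossed products of regular
cubical $\mathbb{Z}$-systems correspond, up to isomorphism, exactly to the pairs consisting of such a group and a
continuous non-negative affine function on its states. The algebras of \cite{GPS} are those for which the function
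vanishes, and none of the others is $\mathcal{Z}$-stable.

\end{document}
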